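# A sharp growth estimate for cross ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that $n$ complex numbers determine at least $n^{3-o(1)}$ distinct cross ratios, as conjectured by Jones. The exponent is best possible, and improves on Rudnev's $2+\frac{2}{11}$. The same bound holds when one of the four variables is pinned at a suitable element of the set, and almost every element is suitable. The proof combines heights in number fields with an entropy argument and the Szemerédi–Trotter theorem.

## Standard notation

- $Y\ll Z$, $Z\gg Y$ and $Y=O(Z)$ mean that $Y$ is at most a constant multiple of $Z$. When $Y\ll Z\ll Y$ we write $Y\approx Z$.
- $Z\gtrsim Y$ means that $Z\gg_\epsilon Y^{1-\epsilon}$ for every $\epsilon>0$.
- Probability, expectation and indicators are $\mathbf P$, $\mathbf E$ and $\mathbf 1$. The projective line over a field $K$ is $\mathbb PK^1=K\cup\{\infty\}$.

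## 1. Results

This section states the new theorems and explains how they relate to earlier work.

### 1.1 Counting cross ratios

The **cross ratio** of four distinct points of a projective line is
$$X(a,b,c,d)=\frac{(a-b)(c-d)}{(b-c)(a-d)}.$$
For a finite set $A$, let $X(A)$ be the set of cross ratios of its quadruples. Let $X_a(A)$ be the set obtained when the first variable is **pinned** at $a$.

Jones [4, Theorem 5.3] proved that $|X(A)|\gg|A|^2$ for sets of reals, and conjectured [4, Section 5.4] that $|X(A)|\gtrsim|A|^3$. The best previous bound is due to Rudnev [7], who obtained $|X(A)|\gtrsim|A|^{2+\frac2{11}}$ for $A\subseteq\mathbb C$. The first result here settles the conjecture.

**Theorem 1.** *If $A\subseteq\mathbb C$ is finite and $|A|\geq4$ then*
$$|X(A)|\gtrsim|A|^3.$$

The exponent is sharp, since translation invariance gives $|X(A)|\ll|A|^3$ for an arithmetic progression. The outcome contrasts with that of the sum-product conjecture over the reals, which Bloom, Sawin, Schildkraut and Zhelezov [2] recently disproved.

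Theorem 1 is a consequence of the second result, in which only three variables move. Here the lower bound matches the trivial upper bound $|A|^3$ up to the $\epsilon$ in the exponent.

**Theorem 2.** *Let $0<\epsilon<1$. If $A\subseteq\mathbb C$ has $n$ elements and $n$ is sufficiently large in terms of $\epsilon$, then some $a\in A$ satisfies*
$$|X_a(A)|>n^{3-\epsilon}.$$

It follows that for large $n$ this inequality holds for all but $n^{1-\epsilon/4}$ elements $a\in A$. Otherwise, applying the theorem to the set of exceptions, with $\epsilon/4$ in place of $\epsilon$, would give a contradiction. Both theorems extend to every field of characteristic zero, because its finitely generated subfields embed in $\mathbb C$.

### 1.2 Method

The bounds of Jones and Rudnev come from incidence theorems, applied to the projective transformations which carry several points of $A$ into $A$. Such theorems say little about transformations carrying only a bounded number of points.

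The approach here starts instead from the proof by OpenAI [5] of the weak pinned distance conjecture. Three ideas are taken from there:

- reading the product formula as an identity for overlapping cells;
- using an extremal configuration to eliminate small cells;
- deducing equidistribution from a second moment over distinct pairs, in the spirit of Bilu's theorem [1].

No result of [5] is assumed.

In the distance problem the pinned level sets are curves. For cross ratios they are surfaces, and the extremal argument is applied to just two of the four variables, using a suitable entropy. This does not yield a contradiction. It yields subsets of $A$, called clusters, whose heights collapse after a change of co-ordinates. A further argument turns the clusters into lines in a single projective space, where the Szemerédi–Trotter theorem produces one cluster that is too large to exist.

### 1.3 Structure

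**Section 2** sets up heights and a measure on discs. **Section 3** puts a hypothetical counterexample into a normal form. **Section 4** carries out the extremal argument and **Section 5** uses it to find clusters. **Section 6** prepares the clusters for comparison with one another, and **Section 7** completes the proof. **Section 8** raises some questions.

## 2. Heights and blocks

This section records the arithmetic that we need and converts the product formula into a covering identity.

### 2.1 Heights

Let $K$ be a number field. By a **place** $v$ we mean either a non-zero prime ideal of its ring of integers, in which case put $\kappa_v=0$, or an embedding of $K$ in $\mathbb C$, in which case put $\kappa_v=1$. The associated absolute values have positive weights $w_v$ such that
$$\sum_vw_v\kappa_v=1,\qquad\sum_vw_v\log|t|_v=0\quad(t\in K^*).$$

For a non-zero vector $x$ over $K$, let $\|x\|_v$ be its maximum norm if $\kappa_v=0$ and its Euclidean norm if $\kappa_v=1$. The **height**
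$$h(x)=\sum_vw_v\log\|x\|_v\geq0$$
depends only on the projective point that $x$ represents. For $t\in K$ put $h(t)=h((t,1))$. The following facts are standard [3, Chapter 1], and their constants do not depend on $K$.

- For $t\neq0$ we have $\sum_vw_v\big|\log|t|_v\big|=2h(t)+O(1)$.
- Boundedly many field operations, applied to numbers of height at most $H$, give a number of height $O(H+1)$. The same bound holds for the roots of a non-zero polynomial of degree at most two whose coefficients have height at most $H$.

In particular, suppose that a projective transformation sends three distinct points of height at most $H$ to points of height at most $H$. Then it has a matrix whose entries have height $O(H+1)$.

For $x,y\in\mathbb PK^1$, represented by vectors, define
$$\gamma_v(x,y)=\log\frac{\|x\|_v\|y\|_v}{|\det(x,y)|_v}\geq0.$$
Then $e^{-\gamma_v}$ is the chordal metric, which is an ultrametric when $\kappa_v=0$. Hence
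$$\gamma_v(x,z)\geq\min\{\gamma_v(x,y),\gamma_v(y,z)\}-\kappa_v.\tag{1}$$
The definitions also give
$$\log|X(a,b,c,d)|_v=\gamma_v(b,c)+\gamma_v(a,d)-\gamma_v(a,b)-\gamma_v(c,d).\tag{2}$$

### 2.2 Blocks

At each place we define a family of **blocks**, each with a **depth**, and a measure $m_v$ on the family.

- Suppose $\kappa_v=0$. The blocks of depth $s>0$ are the classes of the equivalence relation $\gamma_v(x,y)>s$, and blocks of different depths are regarded as different. The measure $m_v$ is counting measure at each depth, integrated against $ds$.
- Suppose $\kappa_v=1$, and use $v$ to place $\mathbb PK^1$ on the Riemann sphere. A block is an open cap of angular radius $\vartheta<\pi/2$, and its depth is $-\log\sin\vartheta$. The measure is $dm_v=4\,du\,d\vartheta/\sin^3\vartheta$, where $du$ is uniform probability measure on the centre of the cap.

**Lemma 3 (Measuring blocks).** *The following hold at every place.*

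1. *For distinct $x,y$, the blocks containing both have measure $\gamma_v(x,y)$, and each has depth less than $\gamma_v(x,y)$.*
2. *The blocks of depth at most $s$ containing a given point have measure $O(s+\kappa_v)$.*
3. *Let $g\in PGL_2(K)$, $s\in\mathbb R$ and $\eta,N>0$, with $N\geq\kappa_v$. Consider the blocks $S$ such that either $S$ or its complement contains $\{x:\log|g(x)|_v\leq s\}$ and is contained in $\{x:\log|g(x)|_v\leq s+\eta N\}$. These have measure $\gg_\eta N$.*

*Proof.* Suppose first that $\kappa_v=0$. Parts 1 and 2 are immediate. For part 3, view the projective line over the completion of $K$ as the set of ends of the Bruhat–Tits tree [8, Chapter II]. Scale the edges so that $\gamma_v(x,y)$ is the length shared by the rays from the base vertex to $x$ and $y$. A point inside an edge determines the block of ends beyond it, and $m_v$ corresponds to length. The required blocks come from a segment of length $\eta N$ on the path from $g^{-1}(0)$ to $g^{-1}(\infty)$.

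Now suppose that $\kappa_v=1$. View the sphere as the boundary of hyperbolic 3-space with centre $o$. A plane at distance $\rho>0$ from $o$ cuts off a block with $\cos\vartheta=\tanh\rho$. So $m_v$ corresponds to the measure $4\cosh^2\rho\,d\rho\,du$ on planes. This measure is invariant under isometries, and by Crofton's formula [6] the planes crossing a geodesic segment have measure equal to its length. The planes separating $o$ from two points $p,q$ therefore have measure
$$\tfrac12\big(\operatorname{dist}(o,p)+\operatorname{dist}(o,q)-\operatorname{dist}(p,q)\big).$$
Let $p,q$ tend to $x,y$ along rays from $o$ which make an angle $\omega$. The limit is $-\log\sin(\omega/2)=\gamma_v(x,y)$. Since two points of a cap are at chordal distance less than $\sin\vartheta$, part 1 follows.

With $\sin\vartheta_0=e^{-s}$, the measure in part 2 is
$$\int_{\vartheta_0}^{\pi/2}\frac{4\sin^2(\vartheta/2)}{\sin^3\vartheta}\,d\vartheta\leq2\int_{\vartheta_0}^{\pi/2}\frac{d\vartheta}{\sin\vartheta}\leq2s+2\log2.$$

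For part 3, impose the inclusions on the whole sphere. By invariance the resulting measure is a function $f(\eta N)$ independent of $g$ and $s$. This function is positive and superadditive, so $f(\eta N)\geq\lfloor N\rfloor f(\eta)\gg_\eta N$. ∎

Let $m=\sum_vw_vm_v$, a measure on the blocks of all places together. Part 1 and the product formula give the covering identity
$$m\{S:x,y\in S\}=\sum_vw_v\gamma_v(x,y)=h(x)+h(y)\qquad(x\neq y).\tag{3}$$

## 3. Normalising a counterexample

This section finds a single scale for the heights in a counterexample.

Suppose that Theorem 2 fails for some $\epsilon$. Then along a sequence $n\to\infty$ there are $n$-element sets in which every pin gives at most $n^{3-\epsilon}$ cross ratios. From now on all objects may depend on $n$, and implicit constants may depend on $\epsilon$. An $o(\cdot)$ bound asserted for a family of objects is uniform over that family. We shall pass to subsequences a bounded number of times.

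Given a scale $H\geq1$, call a subset of $\mathbb PK^1$ a **cluster** if some element of $PGL_2(K)$ sends all of its points to points of height $o(H)$.

**Lemma 4 (Normal form).** *There are a number field $K$, a set $A\subseteq\mathbb PK^1$ and a scale $H\geq1$ such that:*

1. *$n^{1-o(1)}\leq|A|\leq n$, and $|X_a(A)|\leq n^{3-\epsilon}$ for every $a\in A$.*
2. *$h(x)\leq H$ and $|h(x)-h(y)|\leq H/\log n$ for all $x,y\in A$.*
3. *If $H\to\infty$ then $A$ contains no cluster of cardinality $n^{1-o(1)}$, even along a subsequence.*

*Proof.* Start with a counterexample $A\subseteq\mathbb C$. Take the $\mathbb Q$-algebra generated by its elements and the reciprocals of their non-zero differences. A quotient by a maximal ideal is a number field $K$. The quotient map is injective on $A$ and preserves equalities between cross ratios, so we may assume that $A\subseteq K$.

Let $H_0$ be the infimum of $\max_{x\in B}h(g(x))$ over all $g\in PGL_2(K)$ and all $B\subseteq A$ with $|B|\geq n^{1-\epsilon/4}$. After replacing $A$ by a projective image, some such $B$ consists of points of height at most $H_0+1$.

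Take any $a\in A$. There are more than $n^{3-\epsilon}$ ordered triples of distinct points in $B\setminus\{a\}$, so two different triples form the same cross ratio with $a$. The projective transformation from one triple to the other fixes $a$ and is not the identity. Its entries have height $O(H_0+1)$. Its fixed point equation therefore gives $h(a)\ll H_0+1$.

Let $H$ be a sufficiently large absolute multiple of $H_0+1$. Every point of $A$ then has height at most $H$, and part 3 holds by the definition of $H_0$. Finally, pass to a subset of at least $n/\lceil\log n\rceil$ points whose heights lie in an interval of length $H/\log n$. ∎

Fix these $K$, $A$ and $H$, and pass to a subsequence on which $H$ is either bounded or tends to infinity. Put $\delta=\epsilon/8$.

## 4. Eliminating light blocks

This section finds two subsets of $A$ for which almost all of the measure in (3) comes from blocks containing a fixed proportion of the points.

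Throughout Sections 4 and 5, fix $B\subseteq A$ with $|B|=n^{1-o(1)}$. Fix also a set $\Gamma\subseteq B\times B$ which omits at most $\delta|B|^2/16$ pairs.

### 4.1 An extremal pair of sets

Choose disjoint $B_1,B_2,B_3,B_4\subseteq B$, each of cardinality $\lfloor|B|/4\rfloor$. Given non-empty $U\subseteq B_1$ and $V\subseteq B_2$, sample $(a,b,c,d)$ uniformly from $U\times V\times B_3\times B_4$. Put
$$\lambda=X(a,b,c,d),\qquad k=\frac1{\mathbf P(b\mid a,\lambda)},$$
where the denominator is the conditional probability of the value of $b$ that was sampled. Thus $\mathbf E\log k$ is the conditional entropy of $b$ given $(a,\lambda)$.

We have $k\geq1$ and $\mathbf Ek\leq|V|$, so $\mathbf E\log k\leq\log|V|$. Since $\log k\leq\log n+k/n$, every event $\mathcal E$ satisfies
$$\mathbf E[\mathbf 1(\mathcal E)\log k]\leq\mathbf P(\mathcal E)\log n+1.\tag{4}$$

Define
$$R(U,V)=\mathbf E[\mathbf 1_\Gamma(a,b)\log k],\qquad\Phi(U,V)=R(U,V)+\log\frac{|U||V|}{(|U|+|V|)^{2+\delta}}.$$

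Consider first $U=B_1$ and $V=B_2$. By Lemma 4, the entropy of $(b,c,d)$ given $(a,\lambda)$ is at least $(\epsilon-o(1))\log n$. Since $a,b,c,\lambda$ determine $d$, one of $b$ and $c$ has at least half of this conditional entropy. Exchanging $b$ and $c$ replaces $\lambda$ by $-1-\lambda$. So after exchanging $B_2$ and $B_3$ if necessary,
$$\mathbf E\log k\geq(4\delta-o(1))\log n.$$
The event $(a,b)\notin\Gamma$ has probability at most $\delta+o(1)$. Hence (4) gives $\Phi(B_1,B_2)\geq(2\delta-o(1))\log n$.

Now fix $U,V$ maximising $\Phi$, and write $R=R(U,V)$. Because $R\leq\log|V|$, we have $\Phi(U,V)\leq\log\min\{|U|,|V|\}$. Therefore
$$|U|,|V|\geq n^{2\delta-o(1)}.\tag{5}$$
Call $(a,b,c,d)$ **rich** if $(a,b)\in\Gamma$ and $k\geq n^\delta$. Quadruples that are not rich contribute at most $\delta\log n$ to $R$, and $R\geq\Phi(U,V)$. So (4) implies
$$\mathbf P\big((a,b,c,d)\text{ is rich}\big)\geq\delta-o(1).\tag{6}$$

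### 4.2 Restricting to a block

For a block $S$, let $\alpha_S,\beta_S,\sigma_S$ be the proportions of $U$, $V$ and $U\cup V$ that it contains. Put
$$p_S=\mathbf P(b\in S\mid a,\lambda).$$
If $a$ and $b$ are close at some place then $\lambda$ tends to record this. The next lemma deduces that confining both to a block costs little entropy on average.

**Lemma 5 (The cost of restriction).**
$$\int\mathbf E\left[\mathbf 1(a,b\in S)\log\frac1{p_S}\right]dm(S)\ll H.$$

*Proof.* Fix a place $v$ and write
$$\ell=\big|\log|\lambda|_v\big|+\kappa_v,\qquad\Delta=\gamma_v(a,c)+\gamma_v(a,d).$$
By (1), one of $\gamma_v(a,b)$ and $\gamma_v(b,c)$ is at most $\gamma_v(a,c)+\kappa_v$. In either case, using (2) in the second,
$$\gamma_v(a,b)\leq\ell+\Delta.$$

For a block $S$ of depth $s$, put $\tau_S=\mathbf P(\Delta>s/2\mid a)$. Let $q_S=1$ if $s\leq2\ell$, and let $q_S=\tau_S$ otherwise. This is a function of $(a,\lambda)$.

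If $a,b\in S$ and $s>2\ell$ then $\Delta>s/2$. In particular $q_S>0$ whenever $a,b\in S$. Since $\Delta$ and $b$ are independent given $a$,
$$\mathbf E\left[\mathbf 1(a,b\in S)\log\frac1{q_S}\right]\leq\mathbf E\left[\mathbf 1(a,b\in S)\,\tau_S\log\frac1{\tau_S}\right]\leq\alpha_S\beta_S.$$
Using $\log t\leq t$ and conditioning on $(a,\lambda)$ also gives
$$\mathbf E\left[\mathbf 1(a,b\in S)\log\frac{q_S}{p_S}\right]\leq\mathbf E[\mathbf 1(a\in S)q_S].$$

Add these inequalities and integrate against $m_v$. By parts 1 and 2 of Lemma 3, the right-hand sides contribute $\mathbf E\gamma_v(a,b)$ and $O(\mathbf E\ell+\mathbf E\Delta)$ respectively. By (2) and (3), the weighted sum of these quantities over all places is $O(H)$. ∎

For fixed $0<\theta<1$, call $S$ **heavy** if $\sigma_S\geq\theta$ and **light** otherwise. Let $\overline\gamma_v$ be the mean of $\gamma_v$ over distinct pairs from $U\cup V$, so that $\sum_vw_v\overline\gamma_v\leq2H$.

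**Lemma 6 (Light blocks are negligible).** *For fixed $\theta$ and sufficiently large $n$,*
$$m_v(\mathrm{heavy})\leq\frac{2\overline\gamma_v}{\theta^2},\qquad\int_{\mathrm{light}}\alpha_S\beta_S\,dm(S)\ll\frac H{\log(1/\theta)}.$$
*The implicit constant is independent of $\theta$.*

*Proof.* A block with at least two points of $U\cup V$ contains a random distinct pair with probability at least $\sigma_S^2/2$. So
$$\int_{|S\cap(U\cup V)|\geq2}\sigma_S^2\,dm_v(S)\leq2\overline\gamma_v.\tag{7}$$
Together with (5), this proves the first bound.

Now let $S$ meet both $U$ and $V$. Passing to $(U\cap S,V\cap S)$ conditions the sample on $a,b\in S$ and replaces $k$ by $kp_S$. Maximality gives $\Phi(U\cap S,V\cap S)\leq\Phi(U,V)$. Multiplying by $\alpha_S\beta_S$ and rearranging yields
$$\begin{aligned}\delta\alpha_S\beta_S\log\frac1{\sigma_S}\leq{}&\mathbf E\big[\mathbf 1(a,b\in S)\big(R-\mathbf 1_\Gamma(a,b)\log k\big)\big]\\&+\mathbf E\left[\mathbf 1(a,b\in S)\log\frac1{p_S}\right]+\alpha_S\beta_S\log\frac{\sigma_S^2}{\alpha_S\beta_S}.\end{aligned}$$

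Integrate over all such blocks, which have finite total measure. By (3), the first term on the right becomes
$$\mathbf E\big[(h(a)+h(b))\big(R-\mathbf 1_\Gamma(a,b)\log k\big)\big].$$
The second factor has mean zero and is at most $\log n$. We may therefore subtract $2\min_{x\in A}h(x)$ from the first factor, after which it lies in $[0,2H/\log n]$. So this term contributes at most $2H$.

The second term contributes $O(H)$ by Lemma 5. The third is at most $\sigma_S^2$, so it contributes $O(H)$ by (7). Hence
$$\int\alpha_S\beta_S\log(1/\sigma_S)\,dm(S)\ll H,$$
which gives the second bound. ∎

## 5. How to find clusters

This section turns Lemma 6 into an equidistribution statement, and then shows that rich quadruples can equidistribute only in the presence of a cluster.

Put
$$N_v=\overline\gamma_v+\mathbf E\big|\log|\lambda|_v\big|+H\kappa_v.$$
Only finitely many $N_v$ are non-zero, and $\sum_vw_vN_v\approx H$. In this section $v$ is a random place, chosen with probability proportional to $w_vN_v$, independently of all sampled points. Write
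$$L(t)=\frac{\log|t|_v}{N_v}.$$

**Lemma 7 (Resampling).** *Let $x$ be a random point of $V$ and let $Z$ be a finitely valued random variable, with $(x,Z)$ independent of $v$. Suppose that:*

- *each value of $x$ has probability $O(1/|V|)$;*
- *two copies of $x$, sampled independently given $Z$, coincide with probability $o(1)$.*

*Let $g\in PGL_2(K)$ be determined by $Z$, and let $Y\in\mathbb R$ be determined by $(Z,v)$. Let $y$ be a uniform point of $U$, independent of everything else. Then*
$$\mathbf E\,\psi\big(L(g(x)),Y\big)-\mathbf E\,\psi\big(L(g(y)),Y\big)\to0$$
*for every fixed smooth compactly supported $\psi$ on $\mathbb R^2$, taken to vanish at infinite arguments. The same holds with $U$ and $V$ exchanged.*

*Proof.* Condition on $Z$ and put $\rho_S=\mathbf P(x\in S\mid Z)$. Let $x',y'$ be further independent copies of $x,y$. Let $\pi$ be the conditional probability that $x=x'$ or $y=y'$, so that $\mathbf E\pi=o(1)$. Define
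$$J_S=\mathbf E\big[(\mathbf 1_S(x)-\mathbf 1_S(y))(\mathbf 1_S(x')-\mathbf 1_S(y'))\,\mathbf 1(x\neq x',\,y\neq y')\bigm|Z\big].$$
On expanding and applying (3), all the heights cancel. Thus $\int J_S\,dm(S)=0$. We also have the two lower bounds
$$J_S\geq(\rho_S-\alpha_S)^2-\pi,\qquad J_S\geq-2\rho_S\alpha_S.$$

Fix $\eta>0$ and let $\mathcal B$ be the set of blocks with $|\rho_S-\alpha_S|>\eta$. Use the first lower bound on $\mathcal B$ and on the heavy blocks, and the second elsewhere. Whenever $\pi\leq\eta^2/2$, this gives
$$\frac{\eta^2}2\,m(\mathcal B)\leq\pi\,m(\mathrm{heavy})+2\int_{\mathrm{light}}\rho_S\alpha_S\,dm(S).$$
Since $\mathbf E\rho_S\ll\beta_S$, Lemma 6 bounds the expectation of the right-hand side by
$$o(H)\theta^{-2}+O\big(H/\log(1/\theta)\big).$$
As $\theta$ is arbitrary, $m(\mathcal B)/H\to0$ in probability. The mean of $m_v(\mathcal B)/N_v$ over the random place is $O(m(\mathcal B)/H)$. So $m_v(\mathcal B)/N_v\to0$ in probability too.

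With probability $1-o(1)$, therefore, each of the families in part 3 of Lemma 3, with $N=N_v$, contains a block outside $\mathcal B$. Let $F_1,F_2$ be the distribution functions of $L(g(x))$ and $L(g(y))$ given $(Z,v)$. On this event,
$$F_2(t-\eta)-\eta\leq F_1(t)\leq F_2(t+\eta)+\eta\qquad\text{for all }t\in\mathbb R.$$
Integration by parts shows that the two conditional expectations of $\psi$ differ by $O_\psi(\eta)$. Since $\eta$ is arbitrary, the conclusion follows. The argument uses only (3), (5) and Lemma 6, which are symmetric in $U$ and $V$. ∎

**Lemma 8 (Finding a cluster).** *We have $H\to\infty$. Moreover, along a subsequence there is a cluster $C\subseteq U\cup V$ such that*
$$\big|\Gamma\cap\big((U\cap C)\times(V\cap C)\big)\big|\gg|U||V|.$$

*Proof.* Sample $a_1,a_2\in U$, $b_1,b_2\in V$, $c\in B_3$ and $d\in B_4$ independently and uniformly. Let $\mathcal E$ be the event that $a_1\neq a_2$, $b_1\neq b_2$ and all four quadruples $(a_i,b_j,c,d)$ are rich. By (6) and two applications of Cauchy–Schwarz, $\mathbf P(\mathcal E)\geq\delta^4-o(1)$. Condition on $\mathcal E$.

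Put $\lambda_{ij}=X(a_i,b_j,c,d)$ and $L_{ij}=L(\lambda_{ij})$. We shall study
$$\mu=X(a_1,b_1,a_2,b_2)=-\frac{\lambda_{11}\lambda_{22}}{\lambda_{12}\lambda_{21}},\qquad D=L(\mu)=L_{11}-L_{12}-L_{21}+L_{22}.$$

**Step 1: $D\to0$ in probability.** The following observation verifies the coincidence hypothesis of Lemma 7. Suppose that, before conditioning, we have $\mathbf P(x=x_0,Z=z,\mathcal E)\leq p\,\mathbf P(Z=z)$ for all $x_0$ and $z$. Then after conditioning the coincidence probability is
$$\frac1{\mathbf P(\mathcal E)}\sum_{z,x_0}\frac{\mathbf P(x=x_0,Z=z,\mathcal E)^2}{\mathbf P(Z=z,\mathcal E)}\leq\frac p{\mathbf P(\mathcal E)}.$$
The other hypothesis holds in each application below because $\mathbf P(\mathcal E)\gg1$.

First take $x=b_1$, $Z=(a_1,a_2,b_2,\lambda_{11})$ and $Y=L_{11}$. Before conditioning, $a_2$ and $b_2$ are independent of $(a_1,b_1,c,d)$, so richness allows $p=n^{-\delta}$. The cross ratio is a projective transformation of each of its variables. Hence Lemma 7 lets us replace $b_1$ in $\mu$ by an independent uniform point $y_1\in U$, while leaving $L_{11}$ as it was.

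Next take $x=b_2$, and let $Z$ list all the other points, including $b_1$ and $y_1$. Now $p=1/|V|$ is allowed, and we may replace $b_2$ by an independent uniform $y_2\in U$. Here and below we ignore the event, of probability $o(1)$, that a new point equals an old one.

The pair $(D,L_{11})$ has now become
$$\big(L(X(a_1,y_1,a_2,y_2)),\,L_{11}\big).$$
Exchanging $y_1$ and $y_2$ preserves the distribution, negates the first co-ordinate and fixes the second. Hence for every test function $\psi$,
$$\mathbf E\psi(D,L_{11})-\mathbf E\psi(-D,L_{11})\to0.\tag{8}$$

The choice of $N_v$ gives $\mathbf E|L_{ij}|\ll1$. So along a subsequence $(L_{ij})$ converges in distribution to an array $(L^*_{ij})$, which is integrable by Fatou's lemma. Let $D^*$ be its alternating sum. Exchanging the rows or the columns preserves the distribution of the array and negates $D^*$. Therefore
$$\mathbf E|D^*|=4\,\mathbf E[\operatorname{sgn}(D^*)L^*_{11}].$$
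By (8), the pairs $(D^*,L_{11}^*)$ and $(-D^*,L_{11}^*)$ have the same distribution, so the right-hand side is zero. Thus $D\to0$ in probability.

**Step 2: $H\to\infty$.** Continue resampling in $X(a_1,y_1,a_2,y_2)$, now with $Y=0$. Replace $a_1$ by an independent uniform point of $V$, and then replace that by an independent uniform point of $U$. Do the same for $a_2$. It follows that $L$ of the cross ratio of four independent uniform points of $U$ tends to zero in probability.

Suppose that $H$ is bounded. Then with probability $\gg1$ the random place has $\kappa_v=1$ and $N_v=O(1)$. Sampling five points of $U$, we obtain five distinct points of $\mathbb P\mathbb C^1$ all of whose cross ratios have modulus $1+o(1)$. Send one of them to $\infty$. The other four are points of the Euclidean plane whose six distances agree up to a factor $1+o(1)$. Rescaling and taking a limit gives four equidistant points in the plane, which is impossible.

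**Step 3: $\mathbf Eh(\mu)=o(H)$.** By (2),
$$\big|\log|\mu|_v\big|\leq\sum_{i,j}\gamma_v(a_i,b_j).$$
Write each term as the measure of the blocks containing $a_i$ and $b_j$, and split these into heavy and light blocks. Lemma 6 gives
$$\mathbf E\max\{|D|-8\theta^{-2},0\}\ll\frac1{\log(1/\theta)}.$$
Since $\theta$ is arbitrary, Step 1 improves to $\mathbf E|D|\to0$. Places with $N_v=0$ have $|\mu|_v=1$. Consequently
$$\mathbf E\sum_vw_v\big|\log|\mu|_v\big|=o(H),$$
and the claim follows because $H\to\infty$.

**Step 4: the cluster.** By Markov's inequality there are $\gg|U|^2|V|^2$ quadruples of distinct points $(a_1,b_1,a_2,b_2)$ with $(a_1,b_1)\in\Gamma$ and $h(\mu)=o(H)$. By averaging, fix $a_2,b_2$ so that the set $\Gamma'$ of corresponding pairs $(a_1,b_1)$ has cardinality $\gg|U||V|$. By Cauchy–Schwarz there is $b_3\in V$ such that $\gg|U||V|$ pairs $(a,b)\in\Gamma'$ also satisfy $(a,b_3)\in\Gamma'$.

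Choose the projective co-ordinate in which $(a_2,b_2,b_3)=(0,\infty,1)$. In this co-ordinate $X(a,b,a_2,b_2)=a/b-1$. For each of the pairs just found, both $a$ and $a/b$ have height $o(H)$, and hence so does $b$. The points occurring in these pairs form the required cluster. ∎

## 6. From clusters to stars

Each cluster comes with its own co-ordinate. This section extracts information that can be compared between different clusters.

We now know that $H\to\infty$. Call an element of $K$ **small** if it has height $o(H)$. Smallness is preserved by boundedly many field operations. Call two non-zero vectors $u,u'\in K^2$ **level** if
$$\sum_vw_v\big|\log\|u\|_v-\log\|u'\|_v\big|=o(H).$$

Put $r=\lceil n^\delta\rceil$. A **star** consists of a **centre** $a\in A$ and $r$ other points of $A$, called **leaves**, where these $r+1$ points have representative vectors $u(x)\in K^2$ such that:

- **(S1)** any two of the vectors are level;
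- **(S2)** each is a linear combination of any two of the others, with small coefficients.

Both properties survive multiplying all the vectors by one non-zero scalar. The **pairs** of the star are the ordered pairs $(a,b)$ with $b$ a leaf.

**Lemma 9 (Finding many stars).** *Let $B\subseteq A$ have cardinality $n^{1-o(1)}$. Along a subsequence, $B$ contains a family of stars, no two sharing a pair, with $\gg|B|^2$ pairs in total.*

*Proof.* Let $\Gamma\subseteq B\times B$ omit at most $\delta|B|^2/16$ pairs. We first find one star whose pairs lie in $\Gamma$.

Take the cluster $C$ from Lemma 8. Its points have representatives $u(x)=Mz_x$, where $M\in GL_2(K)$, one co-ordinate of $z_x$ is $1$, and $h(z_x)\leq H'$ for some $1\leq H'=o(H)$. Property (S2) follows from Cramer's rule. By considering three points of $C$, we may scale $M$ so that its entries have height $O(H)$.

Using operator norms, define
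$$e_v(x)=\log\frac{\|M\|_v\|z_x\|_v}{\|Mz_x\|_v},\qquad e(x)=\sum_vw_ve_v(x).$$
Since $\|M^{-1}\|_v=\|M\|_v/|\det M|_v$, we have
$$0\leq e_v(x)\leq\log\frac{\|M\|_v^2}{|\det M|_v}.$$
The weighted sum of the right-hand side over all places is $O(H)$. For distinct $x,x'\in C$, expressing an arbitrary vector in the basis $z_x,z_{x'}$ by Cramer's rule gives
$$\min\{e_v(x),e_v(x')\}\leq\gamma_v(z_x,z_{x'})+\kappa_v.$$
This time the weighted sum of the right-hand side is $O(H')$.

A sum of non-negative numbers is at most their maximum plus the sum of their pairwise minima. So any $j$ distinct points of $C$ satisfy
$$e(x_1)+\dots+e(x_j)\ll H+j^2H'.$$
Let $j\to\infty$ slowly enough that $j\leq\log n$ and $jH'=o(H)$. Discard the $j$ points with the largest values of $e$. Each remaining point has $e(x)\ll H/j+jH'=o(H)$. Since $\|z_x\|_v\geq1$, it follows that
$$\sum_vw_v\big|\log\|u(x)\|_v-\log\|M\|_v\big|\leq e(x)+h(z_x)=o(H).$$
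So the remaining points satisfy (S1).

By (5), discarding has removed only $o(|U||V|)$ of the pairs supplied by Lemma 8. Some remaining point of $U$ therefore has $\gg|V|$ remaining neighbours in $\Gamma$. This is more than $r$, so we have a star.

The $o(H)$ bound for this star can be taken uniform in $\Gamma$. Indeed, for each $n$ there are finitely many choices of $\Gamma$, and we may apply the argument to one whose best available bound is largest. Now select stars greedily, taking $\Gamma$ to be the set of unused pairs, until more than $\delta|B|^2/16$ pairs have been used. ∎

## 7. Proving Theorems 1 and 2

This section applies Lemma 9 three times in order to contradict Lemma 4. The last application is combined with the complex Szemerédi–Trotter theorem [9, 10], in the following form.

**Theorem 10 (Tóth, Zahl).** *Given $N$ points in $\mathbb C^2$ and $t\geq2$, the number of lines containing at least $t$ of them is $O(N^2/t^3+N/t)$.*

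*Proof of Theorem 2.* Suppose that the theorem fails, and take $A$ as in Lemma 4.

**Step 1: common representatives.** Apply Lemma 9 to $A$. Some point is the centre of stars having $\gg|A|$ leaves between them. Let $A_1$ be this set of leaves. Rescale the vectors of these stars so that they all give the centre the same vector. This assigns a representative $\phi(x)$ to each $x\in A_1$, and any two of the $\phi(x)$ are level.

Now take any star contained in $A_1$, with vectors $u(x)$, and write $\phi(x)=t_xu(x)$. Both families of vectors are level, so
$$\sum_vw_v\big|\log|t_x/t_{x'}|_v\big|=o(H).$$
Hence every ratio $t_x/t_{x'}$ is small. Thus *every star in $A_1$ satisfies (S2) with the vectors $\phi(x)$.*

**Step 2: a common basis.** Call $x_0,\dots,x_j\in A_1$ **free** if every non-trivial linear relation among $\phi(x_0),\dots,\phi(x_j)$ has a coefficient of height $\gg H$. Say that they **span** $x$ if $\phi(x)$ is a linear combination of these vectors with small coefficients. We shall find boundedly many free points that span $\gg|A_1|$ points.

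Apply Lemma 9 to $A_1$, obtaining stars with at least $c_0|A_1|^2$ pairs for a constant $c_0>0$. Delete pairs by repeatedly applying two rules:

- if a star has fewer than $r/4$ pairs left, delete them all;
- if a point is the leaf in fewer than $c_0|A_1|/4$ remaining pairs, delete those pairs.

Each rule removes at most a quarter of the original pairs in total. So the set $Q$ of surviving leaves is non-empty.

Suppose that we have free points $x_0,\dots,x_j$ spanning a set $Q_j\subseteq Q$ with $|Q_j|\gg r^j$. To begin, take any $x_0\in Q$ and $Q_0=\{x_0\}$. There are $\gg|A_1||Q_j|$ surviving pairs with leaf in $Q_j$. By averaging there is a set $A_2\subseteq A_1$ of $\gg|A_1|$ points, each of which is the centre in $\gg|Q_j|$ of these pairs.

After passing to a subsequence, one of two cases holds.

- For every $a\in A_2$ there is a non-trivial relation with small coefficients among $\phi(x_0),\dots,\phi(x_j),\phi(a)$. By freeness the coefficient of $\phi(a)$ is non-zero. So all of $A_2$ is spanned, and we stop.
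- For some $a\in A_2$ the points $x_0,\dots,x_j,a$ are free. No star centred at $a$ can have two leaves in $Q_j$, since (S2) would then show that $a$ is spanned. So $\gg|Q_j|$ stars centred at $a$ have a surviving leaf in $Q_j$. Their surviving leaves form disjoint subsets of $Q$, each of cardinality at least $r/4$. By (S2), all these leaves are spanned by $x_0,\dots,x_j,a$. Take their union as $Q_{j+1}$, put $x_{j+1}=a$ and continue.

Since $r\geq n^\delta$ and $|Q|\leq n$, the process stops with $j\leq1/\delta$. We obtain a set $A_2$ of cardinality $n^{1-o(1)}$ and, for each $x\in A_2$, a vector $\xi(x)\in K^{j+1}$ with small entries such that
$$\phi(x)=\sum_{i=0}^j\xi_i(x)\phi(x_i).$$
The $\xi(x)$ represent distinct points of $j$-dimensional projective space, because no two of the $\phi(x)$ are proportional.

**Step 3: a long line.** Apply Lemma 9 to $A_2$. Three points of one star satisfy $\phi(x)=s\phi(x')+t\phi(x'')$ with $s,t$ small. The entries of
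$$\xi(x)-s\xi(x')-t\xi(x'')$$
are then the small coefficients of a relation among the $\phi(x_i)$. By freeness they vanish. So $\xi$ sends each star into a line.

Put $N=|A_2|$. Among the $N$ projective points $\xi(x)$, we have shown that $\gg N^2$ pairs lie on lines containing at least $r$ of the points. Embed $K$ in $\mathbb C$ and map the points to $\mathbb C^2$ by a generic projection, which preserves distinctness, collinearity and non-collinearity.

We now argue as in the usual proof of Beck's theorem. By Theorem 10 and dyadic summation, lines with between $r$ and $\eta N$ points account for
$$O(N^2/r+\eta N^2)$$
pairs. Taking $\eta$ to be a sufficiently small constant, we find a line containing $\gg N$ points.

Fix two points $\xi(x'),\xi(x'')$ on this line. Every $\xi(x)$ on the line equals $s_x\xi(x')+t_x\xi(x'')$, where $s_x,t_x$ are small by Cramer's rule. Hence
$$\phi(x)=s_x\phi(x')+t_x\phi(x'').$$
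The inverse of the matrix with columns $\phi(x'),\phi(x'')$ sends each such $x$ to the point $[s_x,t_x]$, which has height $o(H)$. So $A$ contains a cluster of cardinality $n^{1-o(1)}$. Since $H\to\infty$, this contradicts part 3 of Lemma 4. ∎

*Proof of Theorem 1.* Apply Theorem 2 and use $X_a(A)\subseteq X(A)$. ∎

## 8. Further work

- **Can the $o(1)$ be removed?** The proof passes to limits and gives no explicit rate. It would be interesting to decide whether $|X(A)|\gg|A|^3$, or at least whether the loss can be made logarithmic.

- **What happens over finite fields?** One might expect Theorem 1 to hold for $A\subseteq\mathbb F_p$ with $|A|<p^{1/3}$. The argument here depends on the product formula, so that case would need a substitute for heights.
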